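# Smooth actions by higher-rank lattices: an entropy gap and superrigidity in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a finite-index subgroup of $\mathrm{SL}(n,\mathbb Z)$, $n\ge3$, or more generally an arithmetic subgroup of an almost $\mathbb Q$-simple group of $\mathbb Q$-rank at least two. We prove a dichotomy for $C^\infty$ actions of $\Gamma$ on closed manifolds of arbitrary dimension. Either the entropy of the action is at least a positive constant depending only on $\Gamma$ and the dimension, or the action is, up to a commuting finite group, the restriction of a smooth action of the ambient Lie group. No invariant measure, geometric structure or hyperbolicity is assumed. We deduce that minimal actions of small entropy fiber over flag manifolds, and that perturbations and smooth factors of projective actions extend to the Lie group.

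## 1. Introduction and formulation of results for $\mathrm{SL}(n,\mathbb Z)$

Margulis's superrigidity theorem says that a linear representation of a higher-rank lattice extends to the ambient Lie group, up to a compact error. The Zimmer program asks what remains true when the target is a diffeomorphism group. In the lowest dimensions the answer is known.

**Theorem** ([BFH], [BRHW]). *Let $\Gamma\subset\mathrm{SL}(n,\mathbb Z)$, $n\ge 3$, have finite index and act smoothly, with infinite image, on a closed connected manifold $M$. Then $\dim M\ge n-1$. If equality holds, a subgroup of index at most two acts, in suitable smooth coordinates, by projective transformations of $\mathbb RP^{n-1}$ or $S^{n-1}$.*

### 1.1. Motivating question

In dimension $n-1$, then, superrigidity holds with target $\mathrm{Diff}(M)$. In dimension $n$ it fails, since the linear action on $\mathbb T^n$ does not extend. We ask what obstructs extension in an arbitrary dimension; compare [F, §5].

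Most results above dimension $n-1$ either restrict the dimension or assume an invariant structure. In dimension $n$, Fisher and Melnick [FM] conjectured a classification, which Rodriguez Hertz and Wang [RHW1] proved for real-analytic actions. Brown and Lee [BL] showed that positive entropy in dimension $n\geq 4$ produces a measurable torus. For volume-preserving actions, see the solution of Zimmer's conjecture by Lee and Miller [LM], and [RHW2].

The closest model for our result is holomorphic. For an action on a compact Kähler manifold, either some element has positive entropy, or a finite-index subgroup lies in the Lie group $\mathrm{Aut}^0(M)$; see [CZ]. We prove a dichotomy of this kind for smooth actions, where no Lie group is given in advance.

### 1.2. Superrigidity below an entropy threshold

Manifolds are closed, connected and of positive dimension. Fix a finite symmetric generating set $S\ni1$ of $\Gamma$, with word length $|\cdot|$. Given an action $\alpha$ and a word $w=(s_1,\dots,s_m)\in S^m$, put
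$$d_w(x,y)=\max_{0\le j\le m}d\bigl(\alpha(s_j\cdots s_1)x,\ \alpha(s_j\cdots s_1)y\bigr).$$
Let $\mathrm{sep}(w,\delta)$ be the largest cardinality of a $\delta$-separated set for $d_w$. The **entropy** of $\alpha$ is
$$h(\alpha)=\lim_{\delta\to0}\ \limsup_{m\to\infty}\frac1m\log\max_{w\in S^m}\mathrm{sep}(w,\delta).$$
This is the fiberwise topological entropy of the skew product over $S^{\mathbb Z}$. Changing $S$ changes it by a bounded factor. It vanishes for all projective actions (§4.4) and is positive for the action on $\mathbb T^n$.

For the rest of this section, $\Gamma\subset \mathrm{SL}(n,\mathbb Z)$ has finite index and $n\ge3$. Let $G$ be the universal cover of $\mathrm{SL}(n,\mathbb R)$ and $\tilde\Gamma\subset G$ the preimage of $\Gamma$. An action $\alpha$ **virtually extends** if, viewed as an action of $\tilde\Gamma$, it has the form
$$\alpha(\gamma)=\rho(\gamma)\kappa(\gamma),$$
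where $\rho$ is a $C^\infty$ action of $G$ and $\kappa\colon\tilde\Gamma\to\mathrm{Diff}^\infty(M)$ is a homomorphism with finite image commuting with $\rho(G)$.

**Theorem 1.1.** *For every $d$ there is $h_0=h_0(\Gamma,S,d)>0$ such that every action $\alpha\colon\Gamma\to\mathrm{Diff}^\infty(M)$ with $\dim M=d$ and $h(\alpha)<h_0$ virtually extends.*

In particular, every smooth action of zero entropy, in every dimension, virtually extends.

### 1.3. Projective factors of minimal actions

Actions without invariant measure are expected to have boundary actions as factors. For minimal actions of small entropy we obtain a smooth, globally defined factor.

**Corollary 1.2.** *Suppose $\alpha$ is minimal and $h(\alpha)<h_0$. Then there are a proper parabolic subgroup $Q\subset G$ and a $\Gamma$-equivariant smooth fibration $M\to G/Q$. Moreover, $\rho$ is induced from an action of $Q$ on the fiber in which $Q^\circ$ acts through an abelian group.*

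### 1.4. Perturbations and smooth factors of projective actions

Local rigidity and smooth factor theorems for flag manifolds are proved in [BRHW]. The next result applies to $\mathbb P(V)$ for every finite-dimensional representation $V$ of $G$.

**Corollary 1.3.** *A smooth action virtually extends if it is either*

1. *sufficiently $C^\infty$-close to a given smooth action of zero entropy, such as the action on a closed invariant submanifold of $\mathbb P(V)$; or*
2. *a continuous factor of the action on a closed $\Gamma$-invariant subset of $\mathbb P(V)$.*

### 1.5. Topology forces entropy

**Corollary 1.4.** *If $M$ is aspherical, or is spin with $\hat A(M)\ne0$, then every smooth action of $\Gamma$ on $M$ with infinite image has $h(\alpha)\ge h_0$.*

## 2. Statement of results for general arithmetic groups

### 2.1. Standing assumptions and the main theorem

Let $\mathbf G$ be a connected, almost $\mathbb Q$-simple algebraic group of $\mathbb Q$-rank at least two, and $\mathfrak g$ its Lie algebra over $\mathbb Q$. Let $\Gamma\subset\mathbf G(\mathbb Q)\cap\mathbf G(\mathbb R)^\circ$ be arithmetic, and let $G$ be the universal cover of $\mathbf G(\mathbb R)^\circ$. Examples are $\mathrm{Sp}(2g,\mathbb Z)$ for $g\ge2$, and $\mathrm{SL}(n,\mathcal O)$ for $n\ge3$ and $\mathcal O$ the ring of integers of a number field.

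**Theorem 2.1.** *Theorem 1.1 holds for all such $\Gamma$ and $G$.*

The proof uses Heisenberg subgroups and does not cover lattices of $\mathbb Q$-rank zero or one. The hypothesis concerns all words in the generators. We do not know whether zero entropy of each individual element suffices.

### 2.2. Outline and sources

We construct the unipotent flows directly.

- By Yomdin's theory [Y], [Gr], small entropy makes each unipotent element very close to a semialgebraic map with few pieces (§3). This theory was used in the Zimmer program in [BL], for semicontinuity of entropy.
- A packing argument produces many approximate returns along Heisenberg orbits. Their commutators fill an arithmetic progression in the center, along which orbits must vary slowly (§5).
- Slow orbits are interpolated by polynomials, and the interpolations converge to a smooth flow (§6).
- Uniqueness of these flows forces the relations of $\mathfrak g$ (§4).

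The packing bound uses Dudley's random separation argument [D]. The doubling step in §5.3 is modeled on Gleason's escape estimates [Gl]. Lemma A.1 is a quantitative relative of a theorem of Fish [Fi]. The algebra in §4.3 is the usual argument for Steinberg-type presentations, as in [BM].

## 3. Entropy, semialgebraic approximation, and the main technical theorem

### 3.1. Conventions

By Nash's theorem we may take $M$ to be a smooth semialgebraic submanifold of $\mathbb R^D$, $D=2d+1$. The nearest-point projection $\pi$ from a tubular neighborhood to $M$ is smooth and semialgebraic. We extend it to $\mathbb R^D$ by a constant value in $M$. Distances are measured in the maximum norm, and $\|f\|_r=\max_{1\le k\le r}\sup\|D^kf\|$.

The letters $R,T$ denote large scales. Constants $C$ may depend on all fixed data, including the parameters $K$ and $r$, but never on a scale, a point, or a varying group element. The same applies to the threshold in "for large $R$".

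A semialgebraic set has **bounded format** if it is a Boolean combination of at most $C$ polynomial inequalities of degree at most $C$. A map has bounded format if its graph does. We use three standard facts [BCR], [PR]:

- first-order definitions preserve bounded format;
- $s$ sets of bounded format divide $\mathbb R^l$ into at most $Cs^l$ membership classes;
- for fixed $k$, a function of one variable of bounded format is, off at most $C$ points, piecewise $C^k$ with monotone derivatives of orders $0,\dots,k$.

A map $f$ has **size** at most $N$ if there are maps $f_i\colon E_i\to\mathbb R^m$, $i\le N$, of bounded format, called its branches, such that $f(y)=f_i(y)$ for the least $i$ with $y\in E_i$. An **$\eta$-approximation** of a map into $M$ is a map into $M$ at uniform distance at most $\eta$ from it.

**Lemma 3.1.**

1. *A composition of maps of sizes $N$ and $N'$ has size at most $NN'$.*
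2. *Given $s$ maps of size $N$ on a subset of $\mathbb R^l$, the domain divides into at most $C(sN)^l$ classes on each of which every map uses a single branch. If $s$ is bounded, the tuple of these maps has size at most $CN^l$.*
3. *A map of size $N$ on an interval is, off at most $CN$ breakpoints, piecewise $C^k$ with coordinatewise monotone derivatives of orders $0,\dots,k$.*

*Proof.* For (1), order pairs of branches lexicographically. For (2), count the membership classes of the sets $E_i$, and order lexicographically those tuples of branches that are used. Part (3) follows from the third fact. ∎

### 3.2. Charts from entropy

We use Yomdin's lemma in the following form [Y], [Gr]. *If $F\colon[0,1]^d\to\mathbb R^D$ satisfies $\|F\|_r\le B$ with $B\ge1$, then the preimage of a unit ball is covered by the images of at most $C(r,d,D)B^{d/r}$ self-maps $\theta$ of $[0,1]^d$ with $\|\theta\|_r\le1$ and $\|F\theta\|_r\le1$.*

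**Lemma 3.2.** *Let $\beta>h(\alpha)$. For each sufficiently large $r$, the following holds for all large $n$. If $|\gamma|\le n$ and $\sigma\colon[0,1]^d\to M$ has $\|\sigma\|_r\le1$, then $[0,1]^d$ is covered by the images of at most $e^{\beta n}$ self-maps $\theta$ with $\|\theta\|_r\le1$ and $\|\alpha(\gamma)\sigma\theta\|_r\le1$.*

*Proof.* Let $e^\lambda$ bound the derivatives of the generators, and fix $m$. Dilate $M$ by $1/\delta$, with $\delta$ so small that on the dilated manifold $\|\sigma'\|_r\le1$ and $|\gamma'|\le m$ imply $\|\alpha(\gamma')\sigma'\|_r\le C_re^{\lambda m}$. Here $C_r$ does not depend on $m$.

Write $\gamma$ as a word $w$ made of $k=\lceil n/m\rceil$ blocks of length $m$. Cover $M$ by $\mathrm{sep}(w,\delta)$ balls of $d_w$-radius $\delta$, and cut the domain of $\sigma$ into cubes of side at most $\delta$. For each cube and ball, apply Yomdin's lemma once per block, with the unit ball around the trajectory of the center. After each block, a bounded subdivision restores $\|\theta\|_r\le1$ for the composed reparametrizations. This produces at most
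$$C\delta^{-d}\,\mathrm{sep}(w,\delta)\,\bigl(C'_re^{\lambda md/r}\bigr)^k$$
maps. Choose $r$ with $\lambda d/r<(\beta-h(\alpha))/2$, and then choose $m$ large. ∎

### 3.3. Heisenberg pairs

A **Heisenberg pair** consists of elements $u,v$ whose commutator $z$ commutes with both. Let $H(T)$ be the set of elements $u^av^bz^c$ with $|a|,|b|,|c|\le T$, together with their inverses. A Heisenberg pair in $\mathrm{Diff}^\infty(M)$ has **exponent** $\epsilon>0$ if there is $\Lambda\ge1$ such that:

- **(D)** $\|g\|_k\le C_kT^{\Lambda k}$ for all $k$, all $T\ge1$ and all $g\in H(T)$;
- **(A)** for every $K$ and all large $T$, each $g\in H(T)$ has a $T^{-K}$-approximation of size at most $T^\epsilon$.

**Proposition 3.3.** *Let $u,v\in\Gamma$ be a Heisenberg pair with $|u^a|,|v^a|\le C_0\log a+O(1)$. Then $\alpha(u),\alpha(v)$ has exponent $\epsilon$ for every $\epsilon>5C_0h(\alpha)$.*

*Proof.* Since $z^c=[u^c,v]$, elements of $H(T)$ have length at most $5C_0\log T$ for large $T$. The chain rule gives (D).

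For (A), cover $M$ by finitely many maps $\sigma$ and apply Lemma 3.2, with $5C_0\beta<\epsilon$. Put $K'=K+\Lambda+1$ and subdivide the domain of each $\theta$ into $CT^{dK'/r}$ cubes. On each cube, $\sigma\theta$ and $g\sigma\theta$ are within $T^{-K'}$ of their Taylor polynomials $p,p'$ of degree $r-1$.

Define a branch on the set of $y\in M$ such that $|p(t)-y|\le T^{-K'}$ for some $t$ in the cube. Its value is $\pi p'(t)$ for the lexicographically least such $t$. It has bounded format and is within $CT^{\Lambda-K'}\le T^{-K}$ of $g$. For large $r$ there are at most $T^\epsilon$ branches. ∎

The same construction shows that a fixed smooth map has $T^{-K}$-approximations of size $T^{\epsilon}$ for every $K$ and every $\epsilon>0$.

### 3.4. Interpolations and tame flows

Let $z$ be a diffeomorphism with $\|z^n\|_1\le C|n|^\Lambda$ for $n\ne0$. An **$(R,K)$-interpolation** at $x$, with integer **modulus** $1\le q\le R^{1/5}$, is a map $\psi\colon[-R,R]\to M$ such that:

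- $\psi(0)=x$;
- $|z^n\psi(t)-\psi(t+n)|\le R^{-K}$ whenever $n\in q\mathbb Z$ and $t,t+n\in[-R,R]$;
- $\psi$ has an $R^{-K}$-approximation of size at most $R^{1/5}$.

**Lemma 3.4.** *For large $R$, two $(R,K)$-interpolations at the same point differ by at most $R^{2\Lambda-K}$.*

*Proof.* Let $q,q'$ be the moduli. The difference of the two approximations is at most $4R^{-K}$ on $qq'\mathbb Z$, and is coordinatewise monotone off $CR^{1/5}$ points. Since $qq'\le R^{2/5}$, some interval $[jqq',(j+1)qq']$ contains none of these points. On it the interpolations differ by at most $6R^{-K}$. Translating this interval by powers of $z^{qq'}$ costs a factor $CR^\Lambda$. ∎

A $C^\infty$ flow $\phi$ is **$\delta$-tame** if $\|\phi_t\|_1$ grows at most polynomially and, for all $K$, all $\delta'>\delta$ and all large $R$, the map $\phi\colon[-R,R]\times M\to M$ has an $R^{-K}$-approximation of size at most $R^{\delta'}$. It is **tame** if it is $\delta$-tame for some $\delta<1/5$.

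**Theorem 3.5.** *Let $u,v\in\mathrm{Diff}^\infty(M)$ be a Heisenberg pair of exponent $\epsilon\le10^{-7}/D$. Then there are an integer $q_0\ge1$ and a $5(D+1)^2\epsilon$-tame flow $\phi$ with $\phi_{q_0}=z^{q_0}$.*

The proof occupies §5 and §6.

## 4. Proof of the main results from Theorem 3.5

### 4.1. Properties of tame flows

**Lemma 4.1.** *Let $\phi$ be a tame flow with generator $\xi$, and let $f=\phi_m$ with $m>0$.*

1. *Smooth conjugacy preserves $\delta$-tameness, and $\phi$ is the only tame flow with time-$m$ map $f$.*
2. *If a smooth vector field $\eta$ is killed by a power of $f_*-1$, then $-[\xi,\eta]=\frac1m(\log f_*)\eta$.*
3. *Every orbit closure contains a zero of $\xi$.*

*Proof.* (1) The first claim follows from Lemma 3.1(1) and the remark after Proposition 3.3. For the second, rescale time so that $m=1$. Orbits are then $(R,K)$-interpolations of modulus one for all $K$, and Lemma 3.4 applies.

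(2) On the space of such fields, the operators $\mathcal L=-\operatorname{ad}\xi$ and $\ell=\frac1m\log f_*$ commute. If $\ell\eta=0$, the flow of $\eta$ commutes with $f$, hence with $\phi$ by (1), so $\mathcal L\eta=0$.

In general we induct on the least $k$ with $\ell^k\eta=0$. The field $\eta'=(\mathcal L-\ell)\eta$ satisfies $\ell\eta'=(\mathcal L-\ell)\ell\eta=0$, so $\mathcal L\eta'=0$. Both operators therefore preserve the finite-dimensional span of $\eta',\eta,\ell\eta,\dots$. On this span $e^{m\mathcal L}=f_*=e^{m\ell}$. Thus $\eta=e^{m(\mathcal L-\ell)}\eta=\eta+m\eta'$, and $\eta'=0$.

(3) An approximation of the orbit on $[0,R]$ has total variation $O(R^{1/5})$. So on some unit interval the orbit oscillates by $O(R^{-4/5})$. Let $R\to\infty$. ∎

### 4.2. Logarithms of unipotent elements

Let $X\in\mathfrak g$ be nilpotent. A **$\delta$-tame logarithm** of $X$ is the generator $\xi(X)$ of a $\delta$-tame flow $\phi^X$ such that $\phi^X_m=\alpha(\exp mX)$ for all sufficiently divisible $m$. By Lemma 4.1(1), a tame logarithm is unique, and
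$$\alpha(\gamma)_*\xi(X)=\xi(\operatorname{Ad}(\gamma)X)\qquad(\gamma\in\Gamma).\tag{4.1}$$

**Proposition 4.2.** *There is $c\ge1$, depending only on $\dim\mathfrak g$, with the following property. Let $\mathfrak u$ be the Lie algebra of a unipotent $\mathbb Q$-subgroup. Suppose it is generated by elements with $\delta$-tame logarithms, where $c\delta<1/5$. Then every element of $\mathfrak u$ has a $c\delta$-tame logarithm, and $-\xi$ is a Lie algebra homomorphism on $\mathfrak u$.*

*Proof.* Let $\mathcal T\subset\mathfrak u$ be the set of elements with $\delta$-tame logarithms. We find $X_1,X_2,\ldots\in\mathcal T$ such that each $\mathfrak u_i=\operatorname{span}(X_1,\dots,X_i)$ is a subalgebra satisfying the conclusion and is an ideal in the next.

Suppose $\mathfrak u_i\ne\mathfrak u$. Its successive normalizers $\mathfrak u_i=\mathfrak v_0\subset\mathfrak v_1\subset\cdots$ in $\mathfrak u$ exhaust $\mathfrak u$. Take the first $j$ for which $\mathcal T\cap\mathfrak v_{j+1}$ contains an element $X_{i+1}\notin\mathfrak u_i$. For divisible $m$, the map $\operatorname{Ad}(\exp mX_{i+1})$ preserves $\mathcal T\cap\mathfrak v_j=\mathcal T\cap\mathfrak u_i$. Hence $X_{i+1}$ normalizes $\mathfrak u_i$.

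By (4.1) and Lemma 4.1(2), $[\xi(X_{i+1}),\xi(Y)]=-\xi([X_{i+1},Y])$ for $Y\in\mathfrak u_i$. These fields therefore integrate to an action of $\exp(\mathfrak u_{i+1}\otimes\mathbb R)$. For $W\in\mathfrak u_{i+1}$ we have
$$\exp(tW)=\exp(p_{i+1}(t)X_{i+1})\cdots\exp(p_1(t)X_1),$$
with $p_j\in t\,\mathbb Q[t]$ of degree at most some $e=e(\dim\mathfrak g)$. The corresponding flow agrees with $\alpha(\exp tW)$ at sufficiently divisible times. By Lemma 3.1(1) it is $c\delta$-tame, with $c=e\dim\mathfrak g$. ∎

By [LMR], $|\gamma|\le C(1+\log\|\gamma\|)$ in a faithful representation of $\mathbf G$. So there is $C_0=C_0(\Gamma,S)$ with $|w^a|\le C_0\log a+O_w(1)$ for every unipotent $w\in\Gamma$. Choose $\epsilon\le10^{-7}/D$ so that $\delta=5(D+1)^2\epsilon$ satisfies $c^{\dim\mathfrak g+4}\delta<1/5$, and set
$$h_0=\epsilon/(5C_0).$$
For the rest of §4.2 and §4.3, assume $h(\alpha)<h_0$.

Fix a maximal $\mathbb Q$-split torus $\mathbf S$, with weight decomposition $\mathfrak g=\mathfrak g_0\oplus\bigoplus_\chi\mathfrak g_\chi$. We use the structure theory of [BT]. The root system is irreducible of rank at least two. For a choice of order, let $\mathfrak n$ and $\mathfrak n^-$ be the sums of the positive and negative root spaces. The simple root spaces generate $\mathfrak n$, and their opposites generate $\mathfrak n^-$. Two roots that are not negatively proportional are both positive for some order.

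**Proposition 4.3.** *Every nilpotent element of $\mathfrak g$ has a tame logarithm, and $-\xi$ is a homomorphism on the Lie algebra of every unipotent $\mathbb Q$-subgroup.*

*Proof.* Let $\mathcal T_j$ be the set of nilpotent elements all of whose $\mathbf G(\mathbb Q)$-conjugates have $c^j\delta$-tame logarithms. By Proposition 4.2, a unipotent subalgebra generated by elements of $\mathcal T_j$ lies in $\mathcal T_{j+1}$. In particular, if $Z\in\mathcal T_j$ and $Y$ lie in a common unipotent subalgebra, then $[Y,Z]\in\mathcal T_{j+1}$. Indeed, it is a linear combination of the elements $\operatorname{Ad}(\exp sY)Z$, $s\in\mathbb Q$.

The algebra $\mathfrak n$ is nonabelian. Let $\mathfrak c$ be the last nonzero term of its lower central series. It is spanned by central brackets $[X,Y]$, and for these $\exp mX,\exp mY$ form a Heisenberg pair. Proposition 3.3 and Theorem 3.5 give $[X,Y]\in\mathcal T_0$. Thus $\mathfrak c\subset\mathcal T_1$.

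The space $\mathfrak c$ is invariant under $\mathfrak g_0+\mathfrak n$. Since $\mathfrak g$ is simple, $\mathfrak g=U(\mathfrak n^-)\mathfrak c$. So a positive root space $\mathfrak g_\chi$ is spanned by vectors obtained from root vectors in $\mathfrak c$ by at most $\dim\mathfrak g$ brackets with negative simple root vectors. If $\chi$ is not simple, none of these brackets pairs negatively proportional roots. Hence $\mathfrak g_\chi\subset\mathcal T_{\dim\mathfrak g+2}$.

Every root is Weyl conjugate to a dominant root, which is positive and not simple. Therefore $\mathfrak n\subset\mathcal T_{\dim\mathfrak g+3}$. Every unipotent $\mathbb Q$-subgroup is conjugate into $\exp\mathfrak n$, and Proposition 4.2 finishes the proof. ∎

### 4.3. Proof of Theorem 2.1

*The Lie algebra.* For a line $\ell$ spanned by a root, put $\mathfrak m_\ell=\bigoplus_{\chi\notin\ell}\mathfrak g_\chi$. This space is nonzero and is normalized by the remaining weight spaces. So $\mathfrak m_\ell+[\mathfrak m_\ell,\mathfrak m_\ell]$ is an ideal, and
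$$\mathfrak g=\mathfrak m_\ell+[\mathfrak m_\ell,\mathfrak m_\ell].\tag{4.2}$$

Let $\hat{\mathfrak g}\subset\mathfrak g\oplus\mathrm{Vect}(M)$ be the Lie algebra over $\mathbb Q$ generated by the elements $\hat X=(X,-\xi(X))$, where $X$ is a root vector. Say that an element $\omega\in\hat{\mathfrak g}$ with first coordinate $W$ is *correct* on a root vector $Z$ if $[\omega,\hat Z]=\widehat{[W,Z]}$. By Proposition 4.3, $\hat X$ is correct on $Z$ whenever their roots are not negatively proportional. With (4.2), this shows that $\hat{\mathfrak g}$ is perfect and that, for each $\ell$, it is generated by the $\hat Z$ with $Z\in\mathfrak m_\ell$.

Now let $X,Y$ have negatively proportional roots $\chi,\chi'\in\ell$. By the Jacobi identity, $[\hat X,\hat Y]$ is correct on the root vectors in $\mathfrak m_\ell$.

- If $\chi+\chi'\ne0$, it follows that $[\hat X,\hat Y]-\widehat{[X,Y]}$ is central.
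- If $\chi+\chi'=0$, then (4.2) and the Jacobi identity show that $[\hat X,\hat Y]$ is correct on all root vectors.

Let $\hat{\mathfrak g}_0$ consist of the elements over $\mathfrak g_0$ that are correct on all root vectors. We have shown that $\hat{\mathfrak g}_0$ and the $\hat X$ span a space stable under brackets with the generators. They therefore span $\hat{\mathfrak g}$. The kernel of $\hat{\mathfrak g}\to\mathfrak g$ lies in $\hat{\mathfrak g}_0$, so it is central. Central extensions of $\mathfrak g$ split and $\hat{\mathfrak g}$ is perfect, so the kernel is zero. We obtain an anti-homomorphism $\xi_{\mathbf S}\colon\mathfrak g\to\mathrm{Vect}(M)$ that equals $\xi$ on $\mathfrak n$ for every order.

*Equivariance.* Let $Y$ be a root vector with root on $\ell$, and put $g=\exp Y$. For a root vector $Z\in\mathfrak m_\ell$, the element $\operatorname{Ad}(g)Z$ lies in $\mathfrak n$ for some order, and is a root vector for $g\mathbf Sg^{-1}$. Such elements generate $\mathfrak g$, so $\xi_{\mathbf S}=\xi_{g\mathbf Sg^{-1}}$. The group generated by the root subgroups is transitive on maximal $\mathbb Q$-split tori. Hence $\xi_{\mathbf S}$ does not depend on $\mathbf S$, and by (4.1) it is $\Gamma$-equivariant.

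*The finite error.* Since $M$ is compact, the real-linear extension of $\xi_{\mathbf S}$ integrates to a smooth action $\rho$ of $G$. It satisfies $\alpha(\gamma)\rho(g)\alpha(\gamma)^{-1}=\rho(\gamma g\gamma^{-1})$. So $\kappa(\gamma)=\rho(\gamma)^{-1}\alpha(\gamma)$ commutes with $\rho(G)$ and is a homomorphism on $\tilde\Gamma$.

Its kernel contains $\exp mX$ for each root vector $X$ and divisible $m$. By the normal subgroup theorem [M], this kernel projects onto a finite-index subgroup of $\Gamma$. Thus $\kappa(\tilde\Gamma)$ is virtually abelian. Every simple factor of $G$ has real rank at least two, so $\tilde\Gamma$ has property (T), and $\kappa(\tilde\Gamma)$ is finite. ∎

### 4.4. Proofs of the corollaries

*Proof of Corollary 1.2.* Here Lie algebras are real. Applying Lemma 4.1(3) successively along a rational central series of $\mathfrak n$ gives a point fixed by $\exp\mathfrak n$.

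Let $\mathfrak h_x$ be the stabilizer algebra of $x$ for $\rho$. Its dimension is upper semicontinuous and $\Gamma$-invariant, hence constant. So $x\mapsto\mathfrak h_x$ is a smooth map to a Grassmannian, equivariant for both $\rho$ and $\alpha$. Its image contains an algebra containing $\mathfrak n$. Taking a limit along a generic one-parameter group of diagonal matrices, we find in the image an algebra $\mathfrak h\supset\mathfrak n$ normalized by the diagonal subgroup.

The normalizer $Q$ of $\mathfrak h$ is parabolic, so the orbit $G/Q$ of $\mathfrak h$ is compact. By minimality it is the whole image. As an ideal of $\mathfrak q$ containing $\mathfrak n$, the algebra $\mathfrak h$ contains $[\mathfrak q,\mathfrak q]$. Finally $Q\ne G$, since otherwise $\rho$ is trivial and $\alpha$ has finite image. ∎

*Proof of Corollary 1.3.* Partition $\mathbb P(V)$ into finitely many semialgebraic sets of diameter less than $\delta$. The itinerary of a point under a word of length $n$ is determined by membership in $O(n)$ subsets of $V$ of bounded format. So $\mathrm{sep}(w,\delta)$ is polynomial in $n$, and the entropy is zero. Entropy does not increase on passing to closed invariant subsets or to factors. This proves (2).

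For (1), apply Lemma 3.2 to the given action with $\beta=h_0/2$, and fix $r$ and $n$ with $d\log 2<nh_0/2$. For a nearby action $\alpha'$ the same maps $\theta$ work after halving their domains. Iterating along a word of length $kn$ covers $M$ by $C(2^de^{\beta n})^k$ parametrized cubes on which all prefixes of the word are uniformly Lipschitz. Hence $h(\alpha')\le\beta+(d\log2)/n<h_0$. ∎

*Proof of Corollary 1.4.* Otherwise $\rho$ is nontrivial, so $\mathrm{Spin}(n)$ acts nontrivially on $M$. But a compact connected group acting effectively on a closed aspherical manifold is a torus [CR], and a nontrivial circle action on a spin manifold forces $\hat A(M)=0$ [AH]. ∎

## 5. Slow points on Heisenberg orbits

In this section $M\subset\mathbb R^D$ is any closed smooth semialgebraic submanifold, and $u,v$ is a Heisenberg pair of exponent $\epsilon\le10^{-5}/D$. Fix $r\ge2$, a large $R$, and $x\in M$. Write
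$$\Delta_b^k(y)=\sum_{s=0}^k(-1)^{k-s}\binom ks z^{sb}y\ \in\mathbb R^D.$$
A point $y$ is **$q$-slow** if $|\Delta^k_b(y)|\le R^{-k}$ for $1\le k\le r$ and all $b=2^jq\le2R$, $j\ge0$.

Let $g=u^{a_1}v^{a_2}z^{a_3}$ be random, with exponents uniform in the box $|a_1|,|a_2|\le R^{10}$, $|a_3|\le R^{20}$. Call an element **moderate** if its three exponents are at most $R^9$ in absolute value. Right multiplication by a moderate element changes the law of $g$ by $O(1/R)$ in total variation.

**Proposition 5.1.** *There is $q\le R^{1/100}$ such that $gx$ is $q$-slow with probability at least $1-R^{-3\epsilon}$.*

### 5.1. A packing estimate

A **test** is a function
$$f(y)=\operatorname{arcsinh}\bigl(R^r\Delta_b^k(y)_i\bigr),\qquad 1\le b\le R^3,\quad 1\le k\le r,\quad 1\le i\le D,$$
where the subscript $i$ selects a coordinate. We call $b$ its step. Tests are bounded by $C\log R$. They measure differences on a logarithmic scale, so they detect even very small oscillations.

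For a family $\mathcal F$ of at most $\log^3R$ tests, define the pseudometric
$$\varrho_{\mathcal F}(y,y')=\sum_{f\in\mathcal F}\mathbb E\,|f(gy)-f(gy')|.$$
Put $\eta=R^{-4\epsilon}$ and $N=R^{32D\epsilon}$. Note that $N^8\le R^{1/100}$.

**Lemma 5.2.** *A set whose points are at pairwise $\varrho_{\mathcal F}$-distance greater than $\eta$ has fewer than $N$ elements.*

*Proof.* Suppose there are $\lceil N\rceil$ such points. In the formula for $f\circ g$, replace each map $z^{sb}g\in H(R^{21})$ by an $R^{-r-1}$-approximation of size $R^{21\epsilon}$. The resulting function $f_g$ is within $C/R$ of $f\circ g$.

Choose $f\in\mathcal F$, the element $g$, and a level $\lambda\in[-C\log R,C\log R]$ at random. The set $\{f_g>\lambda\}$ separates any two given points of our set with probability at least $\eta/\log^5R$. By a union bound, some $n\le R^{5\epsilon}$ sets of this form separate all pairs.

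By Lemma 3.1(2), $M$ divides into $C(nR^{21\epsilon})^D$ classes, on each of which these $n$ sets coincide with sets of bounded format. Each class thus contains at most $Cn^D$ of our points. The total is at most $CR^{31D\epsilon}<N$, a contradiction. ∎

### 5.2. An almost trivial progression in the center

Write $\|g'\|_{\mathcal F}=\varrho_{\mathcal F}(g'x,x)$. Applying a moderate element to both arguments changes $\varrho_{\mathcal F}$ by at most $\eta$. So if all the partial products $g_1\cdots g_j$ are moderate, then
$$\|g_1\cdots g_l\|_{\mathcal F}\le\sum_j\bigl(\|g_j\|_{\mathcal F}+\eta\bigr).\tag{5.1}$$

**Lemma 5.3.** *There is $q\le R^{1/100}$ such that $\|z^n\|_{\mathcal F}\le C\eta\log^3R$ for all $n\in q\mathbb Z$ with $|n|\le R^4$.*

*Proof.* Let $X=\lceil R^4\rceil$. By Lemma 5.2, at least $X/N$ of the points $u^ax$, $1\le a\le X$, lie within $\eta$ of a single one of them. Subtracting its index gives a set $A\subset[-X,X]$ with $|A|\ge X/N$ and $\|u^{\pm a}\|_{\mathcal F}\le3\eta$ for $a\in A$. There is a similar set $B$ for $v$.

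Since $z^{ab}=[u^a,v^b]$, we get $\|z^{\pm ab}\|_{\mathcal F}\le16\eta$ for $a\in A$ and $b\in B$. Now apply Lemma A.1 and (5.1). The partial sums that occur are at most $CX^2\log^3X\le R^9$. ∎

### 5.3. Proof of Proposition 5.1

Let $\mathcal F(q)$ be the family of all tests with step $2^jq\le R^3$. It has $O(\log R)$ elements. We first find a $q$ that works for its own family.

Put $m=\lceil\log_2R\rceil$ and $q_0=1$. For $1\le l\le m$, let $q_l$ be given by Lemma 5.3 for $\mathcal F(q_0)\cup\dots\cup\mathcal F(q_{l-1})$. The numbers $\gcd(q_l,\dots,q_m)$ form a divisibility chain bounded by $R^{1/100}$, so two consecutive ones agree. Hence some $q=q_p$ is an integer combination $\sum_{l>p}c_lq_l$. Reducing $c_l$ modulo $q_m$ for $l<m$, we may assume $|c_lq_l|\le R^{1/2}$ for all $l$. Each $q_l$ with $l>p$ works for $\mathcal F(q)$. By (5.1),
$$\|z^n\|_{\mathcal F(q)}\le C\eta\log^4R\qquad(n\in q\mathbb Z,\ 0\le n\le rR^3).$$

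Put $\tau=1/\log^2R$. Since $z$ is central, Markov's inequality and a union bound show that with probability at least $1-R^{-3\epsilon}$, the point $y=gx$ satisfies
$$|f(z^{sb}y)-f(y)|\le\tau\qquad\text{for all } f\in\mathcal F(q)\text{ and }0\le s\le r,\tag{5.2}$$
where $b$ is the step of $f$. We claim that every such $y$ is $q$-slow.

Fix $k$ and $i$, and write $\Phi_b=\Delta^k_b(\cdot)_i$ for $b=2^jq\le R^3$. If $|\Phi_b(y)|\ge R^{-r}$, then (5.2) gives $|\Phi_b(z^{sb}y)-\Phi_b(y)|\le4\tau|\Phi_b(y)|$. The identity
$$\Phi_{2b}(y)=\sum_{s=0}^k\binom ks\Phi_b(z^{sb}y)$$
then yields $|\Phi_{2b}(y)|\ge2^k(1-4\tau)|\Phi_b(y)|$.

Suppose $|\Phi_b(y)|>R^{-k}$ for some $b=2^jq\le2R$. Double the step until it reaches $b'\in(R^3/2,R^3]$. This takes $O(\log R)$ doublings, so
$$|\Phi_{b'}(y)|\ge\tfrac12(R^2/4)^kR^{-k}.$$
For large $R$ this is impossible, because $M$ is bounded. ∎

## 6. Constructing the flow: proof of Theorem 3.5

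### 6.1. Polynomial interpolation

Let
$$P_{b,y}(t)=\sum_{k=0}^{r-1}\binom{t/b}{k}\Delta_b^k(y)$$
be the polynomial of degree less than $r$ taking the value $z^{lb}y$ at $t=lb$ for $0\le l<r$. For integers $l\ge r$, Newton's formula reads
$$z^{lb}y-P_{b,y}(lb)=\sum_{s=0}^{l-r}\binom{l-1-s}{r-1}\Delta^r_b(z^{sb}y).\tag{6.1}$$

**Proposition 6.1.** *For every $K$ there is $r$ such that the following holds for large $R$. Given six points $x_1,\dots,x_6$, there are $g\in H(R^{21})$ and integers $q\le R^{1/100}$ and $b\in[R,2R]$ such that each map*
$$t\mapsto g^{-1}\pi P_{b,gx_j}(t)$$
*is an $(R,K)$-interpolation at $x_j$ with modulus $q$. Its approximation can be taken of size $R^{21\epsilon}$, and $P_{b,gx_j}$ stays within $C/R$ of $M$ on $[-R,R]$.*

*Proof.* The diagonal action on $M^6\subset\mathbb R^{6D}$ has exponent $6\epsilon\le10^{-5}/(6D)$. The bound on size follows by applying (A) to $g^{-1}$ on $M$. For the other assertions it therefore suffices to treat one point $x$ under the hypotheses of §5.

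Take $q$ from Proposition 5.1, take $b=2^jq\in[R,2R)$, and let $L=\lceil R^{2\epsilon}\rceil$. By a union bound over $O(L\log R)$ moderate translates, there is $g_0$ in the box of §5 with the following property. Writing $y_i=z^{ib}g_0x$, the points $z^{sb'}y_i$ are $q$-slow for all $0\le i\le L$, $0\le s\le r$ and $b'=2^{j'}q\le b$.

Fix $i\le L$. For $b'<b$, formula (6.1) shows that $P_{2b',y_i}-P_{b',y_i}$ is $O(R^{-r})$ at the $r$ nodes of $P_{2b',y_i}$, hence on $[0,2b']$. Since $P_{q,y_i}(q)=z^qy_i$, summing over $b'$ gives
$$|P_{b,y_i}(q)-z^qy_i|\le CR^{-r}\log R.\tag{6.2}$$

Put $P=P_{b,y_0}$. By slowness, $P$ stays within $CL/R$ of $y_0$ on $[-2b,(L+2)b]$. By (6.1), $|P(lb)-y_l|\le CL^rR^{-r}$ for $0\le l<L+r$. Hence
$$|P(ib+t)-P_{b,y_i}(t)|\le R^{-r/2}\qquad(|t|\le2b,\ 0\le i\le L).\tag{6.3}$$

Consider the defect $E(t)=z^q\pi P(t)-\pi P(t+q)$. By (6.2) and (6.3), $|E(ib)|\le CR^{\Lambda-r/2}$ for $0\le i\le L$. Replace $z^q$ by an $R^{-r}$-approximation of size $R^\epsilon$. Then $E$ becomes coordinatewise monotone off $CR^\epsilon$ points. This number is $o(L)$, so for some $0<i<L$ we have $|E|\le CR^{\Lambda-r/2}$ on the whole interval $[(i-1)b,(i+1)b]$.

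Set $g=z^{ib}g_0$ and $\sigma=\pi P_{b,gx}$. By (6.3),
$$|z^q\sigma(t)-\sigma(t+q)|\le CR^{\Lambda-r/2}\qquad(|t|\le R).$$
Telescope to pass from $z^q$ to $z^n$ for $n\in q\mathbb Z$, and then apply $g^{-1}$, which commutes with $z$. By (D) the resulting error is at most $R^{30\Lambda-r/2}$. Take $r\ge2K+60\Lambda$. The last assertion holds because $gx$ is $q$-slow. ∎

### 6.2. The limiting flow

Fix $x$ and $K\ge3\Lambda$. Apply Lemma 3.4 to the interpolations of Proposition 6.1 at scales $R$ and $R'\in[R,2R]$. Summing over dyadic scales shows that they converge locally uniformly as $R\to\infty$, with error $O(R^{2\Lambda-K})$ on $[-R,R]$. By the same lemma, the limit is independent of $K$ and of all choices. Call it $t\mapsto\phi_tx$. Since $K$ is arbitrary, we obtain:

**(I)** *For every $K$ and large $R$, the curve $t\mapsto\phi_tx$ is an $(R,K)$-interpolation with an approximation of size $R^{21\epsilon}$. Any six points admit a common modulus $q\le R^{1/100}$.*

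For all $K$ and large $R$, the curves $t\mapsto\phi_{s+t}x$ and $t\mapsto z\phi_tx$ are $(R,K)$-interpolations at $\phi_sx$ and $zx$ respectively. Lemma 3.4 gives $\phi_{s+t}=\phi_t\phi_s$ and $z\phi_t=\phi_tz$.

For regularity, consider the following condition.

**(C$_k$)** *For every $K$ there is $r$ such that, for large $R$, any $k+1$ points $x_j$ admit a common $g\in H(R^{21})$ and $b\in[R,2R]$ with the following property: for $|t|\le R$, the point $P_{b,gx_j}(t)$ is within $C/R$ of $M$, and $|g^{-1}\pi P_{b,gx_j}(t)-\phi_tx_j|\le R^{-K}$.*

**Lemma 6.2.** *If (C$_k$) holds, then $\phi$ is $C^s$ for every integer $s<k/2$, and its $C^s$ norm on $[-T,T]\times M$ grows at most polynomially in $T$.*

*Proof.* Work in a chart of $\mathbb R\times M$. Take $k+1$ points of $[-T,T]\times M$ in arithmetic progression, with common difference $\tau$, $|\tau|\le1$. Apply (C$_k$) with $K=50\Lambda k$ and $R=T|\tau|^{-1/(100\Lambda)}$, where $T$ is large.

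Multiply $g^{-1}\pi$ by a fixed cutoff function supported in the tubular neighborhood and equal to one near $M$. By (D), its composition with $(t,x)\mapsto P_{b,gx}(t)$ has $C^k$ norm at most $CR^{50\Lambda k}$ on $|t|\le R$. So the $k$-th difference of $\phi$ along the progression is at most
$$C(R^{50\Lambda}|\tau|)^k+CR^{-K}\le CT^{50\Lambda k}|\tau|^{k/2}.$$
The case $k=1$ gives continuity. The lemma then follows from the characterization of Hölder–Zygmund spaces by finite differences [T, §2.5.12]. ∎

Proposition 6.1 gives (C$_5$), so $\phi$ is a $C^2$ flow.

### 6.3. The discrepancy has finite order

**Lemma 6.3.** *The diffeomorphism $\zeta=\phi_{-1}z$ has finite order.*

*Proof.* Choose $B\ge1$ such that $\|\zeta^n\|_2,\|\phi_n\|_2\le R^B$ for $|n|\le R$ and $R$ large. Let $R=|n|$ be large, and let $x,x'\in M$. Take a common modulus $q$ from (I), with $K=3B+5$. Choose $n'\equiv n \pmod q$ with $|n'|<q$ and $|n-n'|\le R$. Then $|z^{n-n'}x-\phi_{n-n'}x|\le R^{-K}$, so
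$$|\zeta^nx-\zeta^{n'}x|\le CR^{-B-5}.\tag{6.4}$$
The same holds for $x'$.

Take $x'$ at distance $R^{-B-2}$ from $x$ in the direction of a unit tangent vector $e$. Taylor's formula gives $|D_x\zeta^ne-D_x\zeta^{n'}e|\le1/R$. Therefore
$$\|\zeta^n\|_1\le\max_{|n'|\le|n|^{1/2}}\|\zeta^{n'}\|_1+\frac1{|n|}.$$
By iteration, the powers of $\zeta$ are uniformly Lipschitz. Their closure is a compact group of bi-Lipschitz homeomorphisms. By the Hilbert–Smith theorem for Lipschitz actions [RS], it is a Lie group.

Iterating (6.4) shows that, for large $R$, each orbit closure is covered by $2R+1$ balls of radius $R^{-3}$. So it contains no connected set with more than one point. The identity component thus acts trivially, and the group is finite. ∎

Fix $q_0$ with $z^{q_0}=\phi_{q_0}$.

### 6.4. Smoothness and tameness

Fix $r\ge 2$, let $R$ be large, and choose $b\in q_0\mathbb Z\cap[R,2R]$. Call $c\in q_0\mathbb Z\cap[0,R^4]$ **good** for $x$ if
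$$|P_{b,z^cx}(t)-z^c\phi_tx|\le CR^{-r}\qquad(|t|\le R).\tag{6.5}$$

We claim that for each $x$, all but a fraction $C/R$ of the values $c$ are good. By (I), the orbit of $x$ on $[-R^5,R^5]$ has an $R^{-r}$-approximation $\psi$ of size $R^{105\epsilon}$. It has at most $R$ breakpoints in the sense of Lemma 3.1(3), with $k=r$. All but a fraction $C/R$ of the values $c$ are at distance greater than $R^2$ from every breakpoint.

For such $c$, the map $\psi$ is bounded with monotone derivatives on $[c-R^2,c+R^2]$. Repeated use of the mean value theorem gives $|\psi^{(r)}|\le CR^{-2r}$ on the middle half of this interval. So on $|t|\le2rR$ the curve $\phi_{c+t}x$ is within $CR^{-r}$ of a polynomial of degree less than $r$. Since $\phi_{c+lb}x=z^{lb}z^cx$, this proves (6.5).

Any fixed number of points therefore have a common good $c$. Taking $g=z^c$ and $r$ large proves (C$_k$) for every $k$. Hence $\phi$ is $C^\infty$, with polynomial growth of derivatives.

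It remains to approximate $\phi$ jointly in $(t,x)$. Both terms in (6.5) have Lipschitz constant in $x$ polynomial in $R$. So, after enlarging $C$, a value that is good for a point of a sufficiently fine net is good for the points near it, and the net can be taken of cardinality $R^{O(1)}$. Choose $c_1,\dots,c_m$ independently at random, with $m$ odd. At a given point of the net, the probability that fewer than half are good is at most $2^m(C/R)^{m/2}$. Thus for some $m$ independent of $R$, there is a choice in which a majority are good for every $x\in M$.

In the expression $z^{-c_i}\pi P_{b,z^{c_i}x}(t)$, replace $z^{-c_i}$ and each $z^{c_i+lb}$ by an $R^{-r}$-approximation of size $N_1=R^{5\epsilon}$. By Lemma 3.1 the resulting map has size at most $CN_1^{D+1}$. When $c_i$ is good for $x$, its value is within $CR^{5\Lambda-r}$ of $\phi_tx$.

Take the coordinatewise median of these $m$ maps and apply $\pi$. This is a $CR^{5\Lambda-r}$-approximation of $\phi$ on $[-R,R]\times M$. By Lemma 3.1(2) its size is at most $CN_1^{(D+1)^2}$. Since $r$ is arbitrary, $\phi$ is $5(D+1)^2\epsilon$-tame. This proves Theorem 3.5. ∎

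## Appendix A. Sums of products of dense sets

**Lemma A.1.** *Let $N$ be large, and let $X\ge N^9$ be an integer with $\log X\le N$. Let $A,B\subset\mathbb Z\cap[-X,X]$ each have at least $X/N$ elements. Then there is $1\le q\le N^8$ such that every multiple of $q$ in $[-X,X]$ is a sum of at most $C\log^3X$ terms $\pm ab$ with $a\in A$, $b\in B$.*

*Proof.* Let $Y=ab$, with $a\in A$ and $b\in B$ independent and uniform. For $\theta\in\mathbb R/\mathbb Z$ put $F(\theta)=|\mathbb E\,e^{2\pi iY\theta}|^2$. Set $Q=N^4$.

*Large values lie near rationals.* By Dirichlet's theorem there is a reduced fraction $p/s$ with $s\le X^2/Q$ and $|\theta-p/s|\le Q/(sX^2)$. Cauchy–Schwarz and the standard estimate for sums of minima [V, Ch. 2] give
$$F(\theta)\le\frac1{|A||B|}\sum_{|l|\le2X}\min\bigl(3X,\|l\theta\|^{-1}\bigr)\le \frac{CN^2}{X^2}\Bigl(\frac Xs+1\Bigr)(X+s\log 2s).$$
If $s>Q$, this is less than $1/2$. So when $F(\theta)\ge1/2$, the point $\theta$ is within $Q/X^2$ of a unique $\bar\theta\in\mathbb Q/\mathbb Z$ of order at most $Q$.

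*A common denominator.* Let $m=\lfloor2\log_2Q\rfloor+1$ and $\Sigma=\{F\ge1-1/(2m^2)\}$. If $Y'$ is an independent copy of $Y$, then $2(1-F(\theta))=\mathbb E|e^{2\pi i(Y-Y')\theta}-1|^2$. So $\sqrt{1-F}$ is subadditive, and every sum of at most $m$ elements of $\Sigma$ has $F\ge1/2$. Since $3Q/X^2<Q^{-3}$, the map $\theta\mapsto\bar\theta$ is additive on such sums. Hence every sum of at most $m$ elements of $\bar\Sigma$ has order at most $Q$.

Choose generators $\bar\theta_1,\dots,\bar\theta_k\in\bar\Sigma$ of the group $\langle\bar\Sigma\rangle$, each outside the subgroup generated by its predecessors. Their subset sums are distinct. There are at most $Q^2<2^m$ elements of order at most $Q$, so $k<m$.

Let $q$ be the order of the cyclic group $\langle\bar\Sigma\rangle$. Each maximal prime power dividing $q$ divides the order of some $\bar\theta_i$. It therefore divides the order of at least half of the subset sums. The geometric mean of these orders is thus at least $q^{1/2}$, and $q\le Q^2=N^8$.

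*Counting representations.* Let $l=\lceil6m^2\log X\rceil$, and let $n\in q\mathbb Z$ with $|n|\le X$. A sum of $l$ independent copies of $Y-Y'$ equals $n$ with probability
$$\int_0^1F(\theta)^l\cos(2\pi n\theta)\,d\theta.$$
On $\Sigma$ we have $\|n\theta\|\le Q/X$, so the cosine is at least $1/2$. Off $\Sigma$ we have $F^l\le X^{-3}$. Finally, $\int F^l$ is the collision probability of a sum of $l$ copies of $Y$, so it is at least $1/(2lX^2+1)$. The displayed integral is therefore positive. ∎
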